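\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\eps}{\varepsilon}
\newcommand{\BB}{\mathbf B}
\newcommand{\yy}{\mathbf y}
\newcommand{\uu}{\mathbf u}
\newcommand{\vv}{\mathbf v}
\newcommand{\EE}{\mathcal E}

\begin{document}

\title[A variational principle for dimension]{A variational principle for dimension in typical smooth dynamical systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For almost every $C^\infty$ diffeomorphism of a compact manifold of any dimension, this paper computes the dimension of the basin of an arbitrary Borel family of ergodic measures. Once a set of zero entropy is discarded, its Hausdorff and packing dimensions both equal the supremum of the Lyapunov dimensions of the measures of positive entropy in the family. No hyperbolicity, domination, conformality or dissipation is assumed. For an attractor, the common value is the exponent $s$ at which the Lebesgue integral of the singular value function $\phi^s(Df^n)$ stops growing exponentially. For a hyperbolic measure, it is approximated by the dimensions of the stable sets of horseshoes.
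\end{abstract}

\maketitle

\section{Introduction}

Two classical theorems measure the part of a dynamical system that is governed by an ergodic measure $\mu$. Bowen \cite{Bow} showed that the basin $G(\mu)$, the set of $\mu$-generic points, has topological entropy $h_\mu(f)$. Katok \cite{Kat} showed that, for a hyperbolic measure of a $C^{1+\alpha}$ diffeomorphism, this entropy is approximated by horseshoes. Avila, Crovisier and Wilkinson \cite{ACW} added control of all Lyapunov exponents on these horseshoes.

The corresponding questions for dimension are understood in conformal settings; for basins see Eggleston \cite{Egg} and Manning \cite{Man}. Cao, Wang and Zhao \cite{CWZ} approximated the dimension of a hyperbolic measure with two Lyapunov exponents by that of horseshoes. On non-conformal repellers they approximated the Lyapunov dimension, a number formed from the entropy and the exponents, by the Carath\'eodory singular dimension of \cite{CPZ}. On a repeller these numbers are upper bounds for the true dimensions \cite{FS1}. They need not be attained \cite{McM}, but equality is expected for typical systems. This was proved for self-affine sets and measures in \cite{Fal,JPS}, for certain non-linear families by Feng and Simon \cite{FS2}, and for generic surface repellers by Li, Pan, Tong and Xu \cite{LPTX}. All these systems have a symbolic coding that persists under perturbation.

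Much less is known about sets that are not uniformly hyperbolic. Douady and Oesterl\'e \cite{DO} and Hunt \cite{Hun} bounded the dimension of an attractor using $\sup_x\phi^s(D_xf^n)$, where $\phi^s$ is the singular value function. This bound ignores entropy and is usually not attained. Farmer, Ott and Yorke \cite{FOY} conjectured that the Hausdorff and box dimensions of a typical attractor agree, and formulas in terms of averaged expansion rates were proposed in \cite{OSY,SBH}. For random compositions of diffeomorphisms, Ledrappier and Young \cite{LY88} computed the dimension of the sample measures.

It is natural to ask whether entropy and exponents determine the dimension of basins and attractors for a typical diffeomorphism, hyperbolic or not. There are two obstacles. First, invariant measures have no continuation when the map is perturbed. Second, a point of $G(\mu)$ need not have the exponents of $\mu$, because expansion can be cancelled at rare times, for instance near tangencies. So even the upper bound is in question.

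In this paper we give a positive answer, up to sets of zero entropy. Theorem \ref{A} is a variational principle for the Hausdorff and packing dimensions of the basin of any Borel family of ergodic measures. It holds for almost every $C^\infty$ diffeomorphism, with no further hypothesis. Theorem \ref{B} shows that for attractors the exact value is obtained from the Douady--Oesterl\'e bound by replacing the supremum with a Lebesgue integral. We then give a condition under which no set has to be discarded, and a dimension approximation by horseshoes. We do not prove the conjecture of \cite{FOY} for the full attractor when that condition fails.

The proofs use Yomdin's theory \cite{Yom83,Yom87}. Its combination with empirical measures follows Burguet \cite{Bur} and Buzzi, Crovisier and Sarig \cite{BCS}, who treat curves on surfaces. The idea of perturbing many branches independently, so as to beat a union bound, is taken from Tsujii \cite{Tsu}. Theorem \ref{B} is an analogue for dimension of the integral formula for entropy of Przytycki \cite{Prz} and Kozlovski \cite{Koz}.

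Section \ref{dp} collects definitions and tools. Section \ref{res} states the main results, and Section \ref{pf} proves them.

\section{Definitions and preliminaries}\label{dp}

Throughout, $M$ is a compact Riemannian manifold without boundary, of dimension $d\ge2$, isometrically embedded in a Euclidean space. The map $f$ is a $C^\infty$ diffeomorphism of $M$, and $R\ge1$ satisfies $\|Df^{\pm1}\|\le e^R$. We write $\BB$ for the closed unit ball of any Euclidean space. The Lyapunov exponents of an ergodic measure are listed with multiplicity in increasing order, $\lambda_1\le\dots\le\lambda_d$, and $\lambda^+=\max\{\lambda,0\}$.

\subsection{Entropy and dimensions of sets}
Let $B_n(x,\eta)$ be the set of $x'$ with $d(f^ix,f^ix')<\eta$ for $0\le i\le n$. For $Z\subset M$, let $h(f,Z,\eta)$ be the infimum of the $t\ge0$ such that $Z$ has countable covers by balls $B_{n_j}(x_j,\eta)$ with $\sum_je^{-tn_j}$ arbitrarily small. The \emph{Bowen entropy} of $Z$ is $h(f,Z)=\sup_\eta h(f,Z,\eta)$. It is stable under countable unions.

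We write $\dim_H$, $\dim_P$ and $\overline{\dim}_B$ for the Hausdorff, packing and upper box dimensions. Recall that $\dim_H\le\dim_P$, and that $\dim_P\bigcup_jX_j\le\sup_j\overline{\dim}_BX_j$ for countable unions.

\begin{definition}
The \emph{essential Hausdorff dimension} of $X\subset M$ with respect to $f$ is
\[
\dim_H^*X=\inf\{\dim_H(X\setminus Z):h(f,Z)=0\}.
\]
The \emph{essential packing dimension} $\dim_P^*X$ is defined in the same way.
\end{definition}

\subsection{Almost every diffeomorphism}
We use the group version of prevalence \cite{Chr,HSY}.

\begin{definition}
A property holds for \emph{almost every} $f\in\mathrm{Diff}^\infty(M)$ if there is a compactly supported Borel probability $\mathbb P$ on $\mathrm{Diff}^\infty(M)$ such that, for all $f_1,f_2\in\mathrm{Diff}^\infty(M)$, it holds for $f_1\circ\psi\circ f_2$ for $\mathbb P$-almost every $\psi$.
\end{definition}

Such a property holds on a $C^\infty$ dense set, and the notion is unchanged by $f\mapsto f^{-1}$. Our statements are invariant under smooth conjugacy, so it suffices to consider the maps $f_0\circ\psi$.

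\subsection{Linear Bowen balls}
The \emph{widths} of a compact convex symmetric set $E$ are
\[
a_i(E)=\inf\{t>0:E\subset L+t\BB\text{ for some subspace $L$ with }\dim L<i\}.
\]
They are monotone in $E$, and for an ellipsoid they are the semi-axes in decreasing order. For a linear map $L$, the numbers $a_i(L)=a_i(L\BB)$ are its singular values. For $s\in[0,d]$ put
\[
e_i(s)=\min\{1,\max\{0,s-i+1\}\},\qquad \phi^s(\cdot)=\prod_{i=1}^da_i(\cdot)^{e_i(s)}.
\]
On linear maps, $\phi^s$ is the usual submultiplicative singular value function. Define
\[
E_n(x)=E_n(f,x)=\{v\in T_xM:\|D_xf^iv\|\le1\text{ for }0\le i\le n\}.
\]
Then
\begin{equation}\label{basic}
e^{-R}E_n(x)\subset E_{n+1}(x)\subset E_n(x),\qquad
Df^jE_{j+l}(x)=Df^jE_j(x)\cap E_l(f^jx).
\end{equation}
The sequence $\log\phi^s(E_n)$ need not be sub-additive. The next lemma measures the defect.

\begin{lemma}\label{linear}
There is $C=C(d)$ such that, with $P=Df^jE_j(x)$ and $F=E_l(f^jx)$,
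\[
\phi^s(E_{j+l}(x))\le C\,\frac{\phi^s(E_j(x))\,\phi^s(F)}{\vol(P+F)}.
\]
\end{lemma}

\begin{proof}
By John's theorem we may assume that $P$ and $F$ are ellipsoids inside $\BB$. Write $P=S\BB$ with $\|S\|\le1$. Let $c_i=a_i(S^{-1}F)$ and $b_i=\min\{1,c_i\}$, so that $a_i(F)\le b_i$. Up to constants, $\BB\cap S^{-1}F$ and $\BB+S^{-1}F$ are ellipsoids with semi-axes $b_i$ and $c_i/b_i$. By \eqref{basic}, the map $(Df^j)^{-1}S$ sends $\BB$ to $E_j(x)$ and $\BB\cap S^{-1}F$ to $E_{j+l}(x)$. Hence $\phi^s(E_{j+l}(x))\le C\phi^s(E_j(x))\prod_ib_i^{e_i(s)}$. Moreover,
\[
\vol(P+F)\le C\frac{\vol F}{\prod_ib_i}\le C\prod_i\frac{a_i(F)}{b_i}\le C\prod_i\Big(\frac{a_i(F)}{b_i}\Big)^{e_i(s)}.
\]
Multiply the two estimates.
\end{proof}

\subsection{Yomdin's estimates}
An \emph{$r$-cube} is a $C^r$ map $\sigma:[0,1]^p\to M$, with $p\le2d$, whose derivatives of orders $1,\dots,r$ have norm at most $1$. We call $p$ its dimension.

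\begin{lemma}[\cite{Yom87,Gro}; see also \cite{Buz}]\label{yomdin}
Let $\eps>0$ and $r\ge10d^2R/\eps$. Let $\mathcal F\subset\mathrm{Diff}^\infty(M)$ be compact, with $\|Dg\|\le e^R$ for $g\in\mathcal F$. There is $C$ such that the following holds for all small $\eta>0$. For $g\in\mathcal F$, an $r$-cube $\sigma$ and points $y_0,\dots,y_n\in M$, there are at most $Ce^{\eps n}$ maps $\theta:[0,1]^p\to[0,1]^p$ such that
\begin{enumerate}
\item their images cover $\{z:d(g^i\sigma(z),y_i)<2\eta\text{ for }0\le i\le n\}$;
\item $\|D\theta\|\le1$, and $\|D(g^i\sigma\theta)\|\le1$ for $0\le i\le n$;
\item $g^n\sigma\theta$ is an $r$-cube.
\end{enumerate}
\end{lemma}

\begin{lemma}[Quantitative Sard theorem \cite{Yom83,YC}]\label{sard}
Let $F:[0,1]^p\to\mathbb R^{p'}$ have derivatives of orders $1,\dots,r$ bounded by $L$. Let $b_1\ge b_2\ge\dots\ge0$ and $0<\rho\le1$. Then the image of $\{z:a_i(D_zF)\le b_i\text{ for all }i\}$ is covered by
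\[
C(p,p',r,L)\,\rho^{-p/r}\prod_i\max\{1,b_i/\rho\}
\]
balls of radius $\rho$.
\end{lemma}

For $p'=d$, $r>p+1$ and $t>0$ this gives
\begin{equation}\label{sardvol}
\vol F(\{z:\phi^d(D_zF)\le t\})\le C\,t^{1-(p+1)/r}.
\end{equation}
Indeed, we may assume $t\le1$. Take $\rho=t$ and sort the points by the dyadic sizes of $\max\{\rho,a_i(D_zF)\}$. There are at most $C(1+|\log t|)^d$ classes, and the image of each has volume at most $Ct^{1-p/r}$.

\subsection{Facts from ergodic theory}

\begin{lemma}\label{weights}
For each finite alphabet $Y$ there is a probability $w$ on $Y^{\mathbb N}$ such that, for every ergodic shift-invariant $\nu$ and $\nu$-almost every sequence,
\[
\limsup_{n\to\infty}-\frac1n\log w(y_1\dots y_n)\le h(\nu).
\]
Here $w(y_1\dots y_n)$ is the measure of the cylinder.
\end{lemma}

\begin{proof}
Let $w$ be a convex combination, with positive coefficients, of all Markov measures of finite order with positive rational transition probabilities. If one of them has order $l$ and transitions $\pi$, Birkhoff's theorem bounds the limit superior by $-\int\log\pi(y_{l+1}|y_1\dots y_l)\,d\nu$. The infimum of these integrals is $h(\nu)$.
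\end{proof}

\begin{lemma}\label{return}
Let $\mu$ be ergodic with $h_\mu(f)>0$. For almost every $x$ and all large $n$, one has $d(f^ix,x)>6e^{-\sqrt n}$ whenever $0<|i|\le n$.
\end{lemma}

\begin{proof}
Take a finite partition $\mathcal P$ with $h_\mu(f,\mathcal P)>0$, such that the $t$-neighborhood of its boundary has measure $O(t)$. It can be generated by small balls with typical radii. By the Borel--Cantelli lemma, for almost every $x$ and all large $l$, all points within $e^{-(R+1)l}$ of $x$ have the same $\mathcal P$-name of length $l$. By the Ornstein--Weiss theorem \cite{OW}, the first return time of this name is exponentially large in $l$. Taking $l=\lfloor\sqrt n/(R+2)\rfloor$ settles $i>0$. For $i<0$ use $f^{-1}$.
\end{proof}

Let $\mu$ be ergodic with $k\ge1$ negative exponents. The following hold for almost every $x$.
\begin{enumerate}
\item[(S1)] The stable manifold $W^s(x)$ is an injectively immersed $C^\infty$ manifold of dimension $k$, with intrinsic metric $d^s$. Local stable manifolds depend measurably on $x$ and are contracted exponentially \cite{Rue,BP}.
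\item[(S2)] For every $x'\in W^s(x)$, one has $\frac1n\log a_i(D_{x'}f^n)\to\lambda_{d+1-i}$. This is the stability of the spectrum under exponentially decaying perturbations \cite[Theorem 4.1]{Rue}.
\item[(S3)] If $\xi$ is a measurable partition subordinate to $W^s$, with conditional measures $\mu^\xi_x$, then by \cite[Section 7]{LY}
\[
\lim_{\eta\to0}\liminf_{n\to\infty}-\frac1n\log\mu^\xi_x\{x':d^s(f^{-i}x',f^{-i}x)<\eta,\ 0\le i\le n\}=h_\mu(f).
\]
\end{enumerate}
Zero exponents are allowed in all three statements. We also recall a standard volume estimate; compare \cite{Prz}.

\begin{lemma}\label{volume}
Let $\mu$ be ergodic, $\Lambda=\sum_i\lambda_i^+$ and $\eps>0$. For almost every $x$ and all large $n$, the set of $x'\in B_n(x,\eps)$ with $a_i(D_{x'}f^n)\ge e^{n(\lambda_{d+1-i}-\eps)}$ for all $i$ has volume at least $e^{-n(\Lambda+\eps)}$.
\end{lemma}

\begin{proof}
Use Lyapunov charts \cite{BP} with a parameter $\eps_1$ much smaller than $\eps$ and the gaps of the spectrum. For large $n$, the charts at $x,\dots,f^nx$ contain the boxes of radius $\varrho=e^{-3\eps_1n}$ and distort lengths by at most $e^{2\eps_1n}$. On these boxes $f$ is $\eps_1$-close in $C^1$ to a block diagonal linear map, whose blocks have norm and conorm $e^{\lambda_i\pm\eps_1}$. The invariant cones at the gaps give the bound on singular values along every orbit that stays in the boxes.

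Take a disc of radius $\varrho$ parallel to the unstable space, at height at most $\varrho e^{-C\eps_1n}$. Its first $n$ graph transforms stay in the boxes, and $f$ expands their volume by at most $e^{\Lambda+C\eps_1}$. So the points of the disc whose orbits stay in the boxes have volume at least $e^{-n(\Lambda+C'\eps_1)}$ in the disc. Integrate over the height.
\end{proof}

\section{Statements of main results}\label{res}

\subsection{The dimension of basins}
For an ergodic measure $\mu$ put
\[
\chi^s(f,\mu)=\sum_{i=1}^de_i(s)\lambda_i^+,\qquad
D(f,\mu)=\max\{s\in[0,d]:\chi^s(f,\mu)\le h_\mu(f)\}.
\]
We call $D(f,\mu)$ the \emph{Lyapunov dimension}. It counts the non-positive exponents in full and then spends the entropy on the weakest positive ones. When all exponents are positive, it is the Lyapunov dimension of \cite{CWZ}. By Ruelle's inequality, $h_\mu(f)\le\chi^s(f,\mu)$ for $D(f,\mu)\le s\le d$.

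Let $\EE$ be a Borel set of ergodic measures. Its \emph{basin} $G(\EE)$ is the set of $x$ such that every limit point of the empirical measures $\frac1T\sum_{i<T}\delta_{f^ix}$ has almost all its ergodic components in $\EE$. Put
\[
D(f,\EE)=\sup\{D(f,\mu):\mu\in\EE,\ h_\mu(f)>0\},
\]
where the supremum of the empty set is $0$. Finally, let
\[
\kappa(x)=\#\Big\{i\le d:\limsup_{n\to\infty}\frac1n\log a_i(E_n(x))=0\Big\}
\]
be the number of directions at $x$ that are not exponentially expanded.

\begin{maintheorem}\label{A}
For almost every $f\in\mathrm{Diff}^\infty(M)$ and every Borel set $\EE$ of ergodic measures of $f$,
\[
\dim_H^*G(\EE)=\dim_P^*G(\EE)=D(f,\EE).
\]
More precisely, the set $Z=\{x\in G(\EE):\kappa(x)>D(f,\EE)\}$ has zero entropy, and
\[
\dim_H(G(\EE)\setminus Z)=\dim_P(G(\EE)\setminus Z)=D(f,\EE).
\]
\end{maintheorem}

We make three comments. First, for a single measure of positive entropy the theorem says $\dim_H^*G(\mu)=D(f,\mu)$, which is the analogue of Bowen's theorem for dimension. Second, sets of zero entropy have to be treated separately, as the basin of a sink shows. Third, the theorem is false for some $f$. Take a product of two hyperbolic automorphisms of $\mathbb T^2$ with different rates. Let $\mu$ be Lebesgue measure on the stronger factor times the Dirac measure at a fixed point of the weaker one. Then $\dim_HG(\mu)=3<D(f,\mu)$.

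\subsection{The dimension of attractors}
An \emph{attractor} is a set $A=\bigcap_{n\ge0}f^n(\overline U)$, where $U\ne\emptyset$ is open and $f(\overline U)\subset U$. Let $\EE(A)$ be the set of ergodic measures on $A$. Define the \emph{averaged Lyapunov dimension}
\[
\dim_{\mathrm{AL}}A=\sup\Big\{s\in[0,d]:\limsup_{n\to\infty}\frac1n\log\int_U\phi^s(D_xf^n)\,dx>0\Big\}.
\]
Points of an attractor are distinguished by their pasts, so the essential dimensions of $A$ are taken with respect to $f^{-1}$.

\begin{maintheorem}\label{B}
For almost every $f\in\mathrm{Diff}^\infty(M)$ and every attractor $A$ of $f$,
\[
\dim_H^*A=\dim_P^*A=\dim_{\mathrm{AL}}A=D(f^{-1},\EE(A)).
\]
\end{maintheorem}

Let $\kappa(A)$ be the least $k\in\{0,\dots,d\}$ for which $\sup_{x\in A}a_{k+1}(E_n(f^{-1},x))$ decays exponentially, where $a_{d+1}=0$. For example, $\kappa(A)\le k$ if $(k+1)$-volumes are uniformly contracted on $A$, or if $A$ carries a uniformly contracted invariant subbundle of codimension $k$.

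\begin{corollary}\label{C}
For almost every $f$ and every attractor $A$,
\[
\dim_{\mathrm{AL}}A\le\dim_HA\le\overline{\dim}_BA\le\max\{\dim_{\mathrm{AL}}A,\kappa(A)\}.
\]
\end{corollary}

Thus no set has to be discarded when $\dim_{\mathrm{AL}}A\ge\kappa(A)$. This holds whenever $A$ has a dominated splitting $E^s\oplus E^{cu}$ with $E^s$ uniformly contracted and volume in $E^{cu}$ uniformly expanded. Indeed, for $k=\dim E^{cu}$ the function $\phi^k(Df^n)$ then grows exponentially near $A$. Tangencies and heterodimensional cycles are allowed.

\subsection{Dimension approximation by horseshoes}
For a horseshoe $\Lambda$, let $W^s(\Lambda)$ be the union of its stable manifolds.

\begin{corollary}\label{D}
For almost every $f$ and every hyperbolic ergodic measure $\mu$ of positive entropy, there are horseshoes $\Lambda_j$ such that
\[
\dim_HW^s(\Lambda_j)=\dim_PW^s(\Lambda_j)\longrightarrow\dim_H^*G(\mu).
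\]
\end{corollary}

The strategy of the proofs is as follows. By Lemma \ref{linear}, expansion is lost only when $\vol(P+F)$ is small. That volume also bounds the probability that a random displacement joins the given past to the given future. We show that, almost surely, every smooth disc satisfies an alternative at most times. Either its itineraries are as rare as this probability predicts, or they pass through very few small balls. In the first case the loss of expansion is offset by a loss of entropy. In the second there is no entropy, and the monotonicity of $E_n$ suffices. The alternative does not mention invariant measures, so it applies to all of them at once. It gives the lower bound too.

\section{Proofs}\label{pf}

\subsection{Random perturbations and a counting estimate}
Put $\delta_n=e^{-\sqrt n}$ and $\gamma_n=e^{-n^{3/4}}$. Let $Q_n$ be a maximal $\delta_n$-separated subset of $M$; we regard the $Q_n$ as disjoint index sets. For $q\in Q_n$, let $B_q$ be the closed ball of radius $\delta_n$ about $q$, and $B'_q$ the open ball of radius $2\delta_n$. For each $n$, the $B_q$ cover $M$ and the $B'_q$ have uniformly bounded multiplicity.

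Fix a finite atlas, and assign to each $q$ a chart that contains it well inside. Take a bump function $\chi_q$ supported in $B_q'$, equal to $1$ near $B_q$, with $\|\chi_q\|_{C^r}\le C_r\delta_n^{-r}$. Let the vectors $\xi_q$ be independent and uniform in the ball of radius $\gamma_n$ of $\mathbb R^d$. Regard $\xi_q$ as a constant vector field in the chart of $q$, and set
\[
X=\sum_{n\ge n_1}\sum_{q\in Q_n}\chi_q\xi_q,\qquad\psi(x)=\exp_xX(x).
\]
Since $\sum_n\gamma_n\delta_n^{-r}<\infty$ for every $r$, for large $n_1$ the maps $\psi$ form a compact subset of $\mathrm{Diff}^\infty(M)$ close to the identity. Let $\mathbb P$ be the law of $\psi$.

Fix $f_0$ and let $f=f_0\circ\psi$. Choose $R$ valid for all these maps. Fix $\eps\in\{1/2,1/3,\dots\}$, and choose in turn:
\begin{itemize}
\item an integer $r\ge10d^2R/\eps$;
\item $\eta<\eps$ such that Lemma \ref{yomdin} holds for all the maps $f^{\pm1}$;
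\item a finite $\eta/2$-dense set $Y\subset M$ with $\#Y\ge2$, and $w$ as in Lemma \ref{weights};
\item $\beta>0$ such that $\sum_{j\le\beta n}\binom nj(\#Y)^j\le e^{\eps n/2}$ for all $n$.
\end{itemize}
Constants $C$ may depend on these choices, but not on times, scales, cubes or points.

A point $x$ \emph{follows} the word $\yy=y_0\dots y_n\in Y^{n+1}$ if $d(f^ix,y_i)<\eta$ for all $i$. Given $n$, a time $0\le m<n$ is \emph{isolated} for $x$ if $d(f^ix,f^mx)>4\delta_n$ for all $0\le i\le n$ with $i\ne m$. A \emph{connection} between $r$-cubes $\sigma$ and $\tau$ is a pair $c=(z,z')$ with $f^n\sigma(z)=\tau(z')$. We apply to $c$ the terms defined for its initial point $x=\sigma(z)$, and we put
\begin{gather*}
P_m(c)=Df^m\big(D_z\sigma(\BB)\cap E_m(x)\big),\\
F_m(c)=E_{n-m}(f^mx)\cap(Df^{n-m})^{-1}D_{z'}\tau(\BB),\\
\omega_m(c)=\vol\big(P_m(c)+F_m(c)\big)+e^{-dRn}.
\end{gather*}

\begin{proposition}\label{key}
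Almost surely, the following holds for all large $n$. For any two $r$-cubes $\sigma,\tau$ of dimension at most $d$, there is a function $p_{\sigma,\tau}:Y^{n+1}\to[0,\infty)$ of total sum at most $e^{9\eps n}$ with the following property. Suppose that a connection $c$ follows $\yy$, and that $I$ is a set of at least $(1-\beta)n$ isolated times for $c$. Then $c$ follows a word $\yy'$ with
\begin{equation}\label{keyineq}
p_{\sigma,\tau}(\yy')\ge\min\Big\{1,\ \min_{m\in I}\frac{w(y_{m+1}\dots y_n)}{\omega_m(c)}\Big\}.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: reduction to exponentially many cubes.}
Put $\zeta=e^{-(d+1)Rn}$ and regard $\sigma$ as defined on $[0,1]^d$. Cut the domain into subcubes of side $\ell$, where $\ell^r$ is comparable to a small multiple of $\zeta$. There are at most $Ce^{\eps n}$ of them. Rescale each to $[0,1]^d$. In a chart, the rescaled map is within $C\ell^r$ in $C^1$ of a polynomial $H$ of degree less than $r$ with coefficients in $\ell^r\mathbb Z$. Replace it by
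\[
\tilde\sigma(z,z'')=H(z)+C'\ell^r\big(z''-(\tfrac12,\dots,\tfrac12)\big),\qquad(z,z'')\in[0,1]^{2d},
\]
where $C'$ is large enough for the last term to absorb the error. The derivatives of $\tilde\sigma$ are $O(\ell)$, so it is an $r$-cube for large $n$. All such maps form a non-random family $\mathcal S_n$ with $\#\mathcal S_n\le e^{Cn}$. For each $z$, one of the maps attached to $\sigma$ has a parameter $\tilde z$ with
\[
\tilde\sigma(\tilde z)=\sigma(z),\qquad D_{\tilde z}\tilde\sigma(\BB)\subset D_z\sigma(\BB)+\zeta\BB.
\]

Do the same for $\tau$. Each connection $c$ gives a connection $\tilde c$ between some $\tilde\sigma$ and $\tilde\tau$, with the same orbit. Since $\zeta\BB\subset E_m(x)$, we have $P_m(\tilde c)\subset2P_m(c)+e^{-dRn}\BB$, and likewise for $F_m$. Thus $\omega_m(\tilde c)\le C\omega_m(c)$. After summing over the at most $Ce^{2\eps n}$ pairs, it suffices to treat $\sigma,\tau\in\mathcal S_n$ and to obtain total sum at most $e^{6\eps n}$.

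\smallskip
\emph{Step 2: a probability estimate.}
Fix $\sigma,\tau\in\mathcal S_n$, a time $m<n$ and a word $\uu\in Y^{m+1}$. Let $S\subset Q_n$ be such that the balls $B'_q$, $q\in S$, are disjoint. For $q\in S$ put
\begin{equation}\label{Sigma}
\Sigma_q^S=\sum_{\vv\in Y^{n-m}}w(\vv)\sup_c\omega_m(c)^{-1}.
\end{equation}
The supremum is over the connections that follow $\uu\vv$, lie in $B_q$ at time $m$, and avoid $\bigcup_{q'\in S}B'_{q'}$ at all other times in $[0,n]$. The events considered below are projections of Borel sets, hence measurable.

Condition on all the vectors except $\xi_q$, $q\in S$. Let $X_S$ and $f_S$ be obtained by setting the latter equal to zero. By the avoidance condition, $\Sigma_q^S$ is a function of $\xi_q$ alone. So these sums are conditionally independent.

Fix $q$ and $\vv$. Let $x_0,\dots,x_n$ be the orbit of a connection $c=(z,z')$ in the supremum. The maps $f$ and $f_S$ agree near $x_i$ for $i\ne m$. Apply Lemma \ref{yomdin} to $f_S$, $\sigma$ and $\uu$, and also to $f_S^{-1}$, $\tau$ and the reverse of $\vv$. This gives at most $Ce^{2\eps n}$ pairs of $r$-cubes
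\[
\sigma_1=f_S^m\sigma\theta,\qquad\tau_1=f_S^{-(n-m-1)}\tau\theta',
\]
which do not depend on $\xi_q$. For one of these pairs, $z=\theta(z_1)$ and $z'=\theta'(z'_1)$. Then $x_m=\sigma_1(z_1)$ and $x_{m+1}=\tau_1(z_1')$, and part (2) of the lemma gives
\begin{equation}\label{incl}
D_{z_1}\sigma_1(\BB)\subset P_m(c),\qquad(D_{x_m}f)^{-1}D_{z_1'}\tau_1(\BB)\subset e^RF_m(c).
\end{equation}

Let $\Xi(x,x')$ be the vector $\exp_x^{-1}(f_0^{-1}x')-X_S(x)$, written in the chart of $q$. Using a cutoff of fixed size, regard $\Xi$ as a map $M\times M\to\mathbb R^d$ with uniformly bounded $C^r$ norm. For $x$ near $B_q$ we have $\Xi(x,fx)=\xi_q$, and so $\partial_1\Xi=-\partial_2\Xi\circ Df$ there. Therefore $\xi_q$ is the value of the map $\Xi\circ(\sigma_1\times\tau_1)$ at $(z_1,z_1')$. By \eqref{incl}, its derivative at this point sends $\BB$ into $\partial_2\Xi\circ Df\,(P_m(c)+e^RF_m(c))$, and so has $\phi^d$ at most $C\omega_m(c)$.

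By \eqref{sardvol}, the conditional probability that some such $c$ has $\omega_m(c)\le t$ is at most
\[
Ce^{2\eps n}\gamma_n^{-d}\,t^{1-(4d+1)/r}.
\]
Now $e^{-dRn}\le\omega_m\le C$ and $(4d+1)dR/r\le\eps$. Summing over dyadic $t$, and using $\sum_\vv w(\vv)=1$, we find that $\Sigma^S_q$ has conditional expectation at most $\frac14e^{4\eps n}$ for large $n$. Markov's inequality and independence give
\begin{equation}\label{prob}
\mathbb P\big(\Sigma_q^S\ge\tfrac14e^{5\eps n}\text{ for all }q\in S\big)\le e^{-\eps n\#S}.
\end{equation}

There are at most $e^{C_1n}$ choices of $(\sigma,\tau,m,\uu)$. Fix an integer $N\ge(C_1+1)/\eps$. There are $e^{O(\sqrt n)}$ sets $S$ with $N$ elements. By the Borel--Cantelli lemma, almost surely, for large $n$ none of the events in \eqref{prob} with $\#S=N$ occurs. Assume this from now on.

\smallskip
\emph{Step 3: there are few rich balls.}
Call $q$ \emph{rich} for $(\sigma,\tau,m,\uu)$ if $\Sigma_q^{\{q\}}>e^{5\eps n}$. We claim that for large $n$ at most $n^2$ points are rich.

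For a rich $q$, choose for each nonzero term of $\Sigma_q^{\{q\}}$ a connection that attains half the supremum. Give it weight $w(\vv)/\omega_m(c)$, and normalize these weights to a probability $\pi_q$. Say that $q$ \emph{obstructs} $q'\ne q$ if $B'_q$ meets $B'_{q'}$, or if the orbits that visit $B'_{q'}$ have $\pi_q$-measure more than $1/(2N)$. Each orbit visits at most $Cn$ of these balls, so $q$ obstructs at most $CNn$ points.

Suppose that more than $n^2$ points are rich. By Tur\'an's theorem there is a set $S$ of $N$ rich points, none of which obstructs another. For each $q\in S$, at least half of $\pi_q$ avoids the other balls $B'_{q'}$, $q'\in S$. Hence $\Sigma_q^S\ge\frac14e^{5\eps n}$ for all $q\in S$, which was excluded in Step 2.

\smallskip
\emph{Step 4: construction of $p_{\sigma,\tau}$.}
Let $l_n=\lfloor\sqrt n/(2R)\rfloor$. Given $c$, $\yy$ and $I$, we build a word $\uu=u_0\dots u_m$ that $c$ follows. Start with $m=0$ and $u_0=y_0$, and repeat the following.
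\begin{enumerate}
\item[(a)] If $m=n$, stop.
\item[(b)] If $m<n$ and $m\notin I$, append the letter $y_{m+1}$.
\item[(c)] If $m\in I$, choose $q\in Q_n$ with $f^mx\in B_q$. If $q$ is not rich for $(\sigma,\tau,m,\uu)$, stop. If it is rich, append the letters nearest to $fq,\dots,f^lq$, where $l=\min\{l_n,n-m\}$.
\end{enumerate}
In (c) the new word is followed by $c$, since $e^{Rl_n}\delta_n<\eta/2$.

The outcome is either a word $\uu\in Y^{n+1}$, or a triple $(m,\uu,q)$ with $q$ not rich. It is determined by the first letter, the times and letters in (b), the rich points met in (c), the stopping time and the last point $q$. By Step 3, the number of possible outcomes is at most
\[
\#Y\cdot e^{\eps n/2}\cdot(n^2)^{n/l_n+1}\cdot(n+1)\cdot\#Q_n\le e^{\eps n}.
\]
For each outcome of the first kind, add $1$ to $p_{\sigma,\tau}(\uu)$. For each outcome of the second kind and each $\vv$, add the $\vv$-term of $\Sigma_q^{\{q\}}$ to $p_{\sigma,\tau}(\uu\vv)$. The total sum is at most $e^{6\eps n}$.

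If the process stops in (a), then \eqref{keyineq} holds with $\yy'=\uu$. If it stops in (c), then $m$ is isolated, so $c$ avoids $B'_q$ at all other times. Thus $c$ enters the supremum for $\vv=y_{m+1}\dots y_n$, and \eqref{keyineq} holds with $\yy'=\uu\vv$.
\end{proof}

Call $f$ \emph{typical} if the conclusion of Proposition \ref{key} holds for every $\eps\in\{1/2,1/3,\dots\}$. Then $f_0\circ\psi$ is typical almost surely. The rest of the argument is deterministic. Until the end of Section \ref{proofA}, the map $f$ is typical.

\subsection{A pressure estimate}
The \emph{itinerary} of $x$ is the sequence $y_0y_1\dots$, where $y_i$ is the point of $Y$ nearest to $f^ix$. Ties are broken by a fixed order.

\begin{lemma}\label{regular}
Let $\mu$ be ergodic with entropy $h>0$, and let $s\in[0,d]$. For almost every $x$, with itinerary $y_0y_1\dots$, and all large $n$, at least $(1-\beta/2)n$ times $0\le m<n$ satisfy
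\begin{enumerate}
\item $d(f^ix,f^mx)>6\delta_n$ for all $0\le i\le n$ with $i\ne m$;
\item $w(y_{m+1}\dots y_n)>e^{-(n-m)h-\eps n/2}$;
\item $\phi^s(E_{n-m}(f^mx))<e^{-(n-m)\chi^s(f,\mu)+\eps n/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $a_i(E_l(x))\le\min\{1,a_i((D_xf^l)^{-1})\}$. By Oseledets' theorem and Lemmas \ref{weights} and \ref{return}, there are $l_0$ and a set of measure more than $1-\beta/4$ on which the following hold for all $l\ge l_0$:
\[
\min_{0<|i|\le l}d(f^ix,x)>6\delta_l,\quad w(y_1\dots y_l)>e^{-l(h+\eps/2)},\quad\phi^s(E_l(x))<e^{-l(\chi^s(f,\mu)-\eps/2)}.
\]
Take the times $m\le n-l_0$ at which $f^mx$ lies in this set, and use Birkhoff's theorem.
\end{proof}

Call an invariant measure \emph{$s$-small} if almost all its ergodic components $\mu$ satisfy $h_\mu(f)\le\chi^s(f,\mu)$.

\begin{proposition}\label{pressure}
For each $s\in[0,d]$ there are functions $p_T:Y^{T+1}\to[0,\infty)$ of total sum at most $Te^{15\eps T}$ with the following property. Put
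\[
X_T=\{x:x\text{ follows a word $\yy\in Y^{T+1}$ with }\phi^s(E_T(x))\le p_T(\yy)\}.
\]
Every compact set of $s$-small measures has a weak-$*$ neighborhood $\mathcal O$ such that, for all large $T$, the set $X_T$ contains every $x$ with $\frac1T\sum_{i<T}\delta_{f^ix}\in\mathcal O$.
\end{proposition}

\begin{proof}
Let $G_n$ be the set of $x$ that follow a word $\yy\in Y^{n+1}$ for which one of the following holds:
\begin{enumerate}
\item[(i)] $w(\yy)>e^{-\eps n}$;
\item[(ii)] at least $(1-\beta)n$ times $m$ are isolated for $x$ and satisfy
\[
\phi^s(E_{n-m}(f^mx))<e^{\eps n}w(y_{m+1}\dots y_n).
\]
\end{enumerate}
The set $G_n$ is open. If $\mu$ is $s$-small, then $\mu(G_n)\to1$. This follows from Lemma \ref{weights} for components of zero entropy, and from Lemma \ref{regular} for the others.

\smallskip
\emph{Step 1: one block.}
Fix a large $n$, and a finite family of $d$-dimensional $r$-cubes $\tau$ covering $M$. For a $d$-dimensional $r$-cube $\sigma$ put
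\[
p_\sigma=e^{\eps n}w+Ce^{\eps n}\sum_\tau p_{\sigma,\tau},
\]
with $C$ a large constant. Its total sum is at most $e^{11\eps n}$. Say that $\sigma$ \emph{carries $x$ at time $j$} if, for some $z$,
\[
\sigma(z)=f^jx\quad\text{and}\quad D_z\sigma(\BB)\subset Df^jE_j(x).
\]
We claim that if moreover $f^jx\in G_n$, then $f^jx$ follows a word $\yy'$ with
\begin{equation}\label{block}
\phi^s(E_{j+n}(x))\le p_\sigma(\yy')\,\phi^s(E_j(x)).
\end{equation}

The ratio $\phi^s(E_{j+n}(x))/\phi^s(E_j(x))$ is at most $1$, which settles case (i). In case (ii), the point $f^jx$ gives a connection $c$ from $\sigma$ to some $\tau$. Let $m$ be one of the times in (ii), and put $P=Df^{j+m}E_{j+m}(x)$ and $F=E_{n-m}(f^{j+m}x)$. Then $P_m(c)\subset P$ by \eqref{basic}. Also $F_m(c)\subset F$ and $e^{-Rn}\BB\subset F$. Hence $\omega_m(c)\le C\vol(P+F)$. By Lemma \ref{linear} and $E_{j+m}(x)\subset E_j(x)$, the ratio is at most
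\[
Ce^{\eps n}\,w(y_{m+1}\dots y_n)/\omega_m(c).
\]
This holds for every such $m$, so \eqref{keyineq} gives \eqref{block}.

\smallskip
\emph{Step 2: concatenation.}
Put $\bar p_\sigma=e^{-11\eps n}p_\sigma+(\#Y)^{-n-1}$, which has total sum at most $2$. If $\sigma$ carries $x$ at time $j$, then $f^jx$ follows a word $\yy'$ for which the ratio is at most
\[
e^{11\eps n}\bar p_\sigma(\yy')\ \text{ if }f^jx\in G_n,\qquad(\#Y)^{n+1}\bar p_\sigma(\yy')\ \text{ otherwise}.
\]
Lemma \ref{yomdin} attaches to $(\sigma,\yy')$ at most $Ce^{\eps n}$ cubes $f^n\sigma\theta$, which we call its successors. By part (2) of that lemma and \eqref{basic}, one of them carries $x$ at time $j+n$.

Fix a finite family of $r$-cubes covering $M$ with $\|D\sigma\|\le e^{-Rn}$. At any time $j_0<n$, every $x$ is carried by one of them. A \emph{code} consists of a time $j_0<n$ and a sequence $\sigma_1,\yy^1,\dots,\sigma_L,\yy^L$, where $L=\lfloor(T-j_0)/n\rfloor$. Here $\sigma_1$ is in the fixed family and $\sigma_{i+1}$ is a successor of $(\sigma_i,\yy^i)$. The weight of the code is $\prod_i\bar p_{\sigma_i}(\yy^i)$. For large $n$, the sum of all weights is at most
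\[
C_n(2Ce^{\eps n})^{T/n}\le C_ne^{2\eps T}.
\]

The first $n$ letters of each $\yy^i$, placed consecutively from time $j_0$, prescribe all but at most $2n$ letters of a word in $Y^{T+1}$. Let $p_T^{(n)}(\yy)$ be $e^{12\eps T}$ times the total weight of the codes that agree with $\yy$. There is $T_n\ge n$ such that $p_T^{(n)}$ has total sum at most $e^{15\eps T}$ for $T\ge T_n$.

Let $\eps'=\eps/(2\log\#Y)$, and let $\mathcal O_n$ be the open set of probabilities that give $G_n$ measure more than $1-\eps'$. Suppose that the empirical measure of $x$ at time $T$ lies in $\mathcal O_n$. For some $j_0<n$, at most $\eps'T/n$ of the points $f^{j_0+in}x$, $0\le i<L$, lie outside $G_n$. Multiplying the estimates for the blocks shows that $x$ follows a word $\yy$ with $\phi^s(E_T(x))\le p_T^{(n)}(\yy)$.

Finally, let $p_T$ be the sum of $p_T^{(n)}$ over all large $n$ with $T_n\le T$. A compact set of $s$-small measures is covered by finitely many $\mathcal O_n$, and we take $\mathcal O$ to be their union.
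\end{proof}

Apply Lemma \ref{yomdin} to $f^{-1}$, to the cubes $\tau$ covering $M$, and to the reverse of a word $\yy\in Y^{T+1}$. It shows that the points that follow $\yy$ are covered by at most $Ce^{\eps T}$ $d$-dimensional $r$-cubes $\sigma$ such that
\begin{equation}\label{cubes}
D_z\sigma(\BB)\subset E_T(\sigma(z))\quad\text{for all }z.
\end{equation}

\begin{lemma}\label{cover}
Let $s<d$, $k=\lfloor s\rfloor$, $b>0$ and $T_0\ge1$. Let $X$ be the set of $x$ such that $x\in X_T$ and $a_{k+1}(E_T(x))\le e^{-bT}$ for all $T\ge T_0$. Then
\[
\overline{\dim}_BX\le s+\eps+17\eps/b.
\]
\end{lemma}

\begin{proof}
Let $\rho$ be small. For $x\in X$, let $T(x)$ be the first $T$ with $a_{k+1}(E_T(x))\le\rho$. By \eqref{basic}, $a_{k+1}(E_{T(x)}(x))\ge e^{-R}\rho$ and
\[
T_0\le R^{-1}|\log\rho|\le T(x)\le b^{-1}|\log\rho|+1.
\]
Fix $T$, a word $\yy$ and one of the cubes in \eqref{cubes}. Consider the points $x$ of this cube with $T(x)=T$ and $\phi^s(E_T(x))\le p_T(\yy)$. Sort them into at most $CT^d$ classes by the dyadic sizes of the widths of $E_T(x)$. By Lemma \ref{sard}, each class is covered by
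\[
C\rho^{-d/r}\prod_{i\le k}\frac{a_i(E_T(x))}{\rho}\le C\rho^{-s-\eps}\,p_T(\yy)
\]
balls of radius $\rho$. Summing over classes, cubes and words gives at most $Ce^{17\eps T}\rho^{-s-\eps}$ balls. Now sum over $T$.
\end{proof}

\subsection{A Frostman measure on stable manifolds}

\begin{proposition}\label{lower}
Let $\mu$ be ergodic with entropy $h>0$. Let $W$ be a set that contains $W^s(x)$ for $\mu$-almost every $x$. Then $\dim_H^*W\ge D(f,\mu)$.
\end{proposition}

\begin{proof}
Let $s=D(f,\mu)$, and let $k$ be the number of negative exponents. By Ruelle's inequality for $f$ and $f^{-1}$, we have $1\le k<s$.

\smallskip
\emph{Step 1: the measure.}
By (S1) and Lusin's theorem, there are a compact set $\Gamma$ with $\mu(\Gamma)>0$ and $r$-cubes $\tau_x:[0,1]^k\to W^s(x)\subset W$, for $x\in\Gamma$. They are embeddings centered at $x$, they vary continuously in $C^1$, and their images are contracted at a uniform exponential rate.

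Take a measurable partition $\xi$ subordinate to $W^s$, with atoms relatively compact in their leaves. Refine it by a fine finite partition with null boundary, and shrink $\Gamma$. We may then assume that there is $\eta_0>0$ such that, for $x\in\Gamma$, the image of $\tau_x$ contains the intrinsic $\eta_0$-neighborhood of $\xi(x)$.

Shrink $\Gamma$ again and take $\eta_1>0$ small. By (S3), we may assume that the intrinsic backward Bowen ball of length $n$ and radius $\eta_1$ about any $x\in\Gamma$ has $\mu_x^\xi$-measure at most $Ce^{-(h-\eps)n}$. By the Brin--Katok theorem \cite{BK}, we may also assume that
\begin{equation}\label{bk}
\mu(\Gamma\cap B_n(x,\eta_1))\le Ce^{-hn/2}\quad\text{for all }x\in M\text{ and }n\ge1.
\end{equation}
For $x_0\in\Gamma$ and $\yy\in Y^{n+1}$ we then have
\begin{equation}\label{cond}
\mu_{x_0}^\xi\{x\in\Gamma:d(f^{i-n}x,y_i)<2\eta\text{ for }0\le i\le n\}\le Ce^{-(h-2\eps)n}.
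\end{equation}
To see this, apply Lemma \ref{yomdin} to $f^{-1}$ and $\tau_{x_0}$, and cut each of the resulting cubes into boundedly many pieces. Each piece that meets the set in \eqref{cond} lies in one of the intrinsic Bowen balls above.

For $x\in\Gamma$, let $W(x)$ be the intrinsic ball about $x$ in $W^s(x)$ of a small fixed radius. Choose this radius and $b>0$ so that
\[
d^s(f^ix',f^ix)<\tfrac12\min\{\eta,\eta_0,\eta_1\}\,e^{-bi}\quad\text{for }x'\in W(x),\ i\ge0.
\]
On pairs $(x,x')$ with $x\in\Gamma$ and $x'\in W(x)$, consider the measure $d\mu(x)\,d\vol_{W(x)}(x')$. For almost every pair and all large $n$:
\begin{enumerate}
\item[(a)] $f^jx\in\Gamma$ for some $j\in[n,2n]$;
\item[(b)] $a_i(D_{x'}f^m)\le e^{m\lambda_{d+1-i}+\eps n}$ for all $i$ and all $0\le m\le n$;
\item[(c)] at least $(1-\beta)n$ times $m$ are isolated for $x'$ and satisfy part (2) of Lemma \ref{regular} for the itinerary of $x$.
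\end{enumerate}
Here (a) follows from Birkhoff's theorem and (b) from (S2). For (c), note that $d(f^ix',f^ix)\le\delta_n$ when $i\ge\sqrt n/b$. So a time $m\ge\sqrt n/b$ given by Lemma \ref{regular} is isolated for $x'$, unless $f^mx'$ is within $4\delta_n$ of some $f^ix'$ with $i<\sqrt n/b$. These points $f^mx'$ are $4\delta_n$-separated, so only $O(\sqrt n)$ times are lost.

Restrict the measure to a compact set $\widehat\Gamma$ of positive measure on which (a)--(c) hold for all $n$ beyond a fixed bound. Let $\nu$ be its image under $(x,x')\mapsto x'$. It is carried by $W$. By \eqref{bk}, $\nu(B_n(x,\eta_1/2))\le Ce^{-hn/2}$ for all $x$. Hence every set of zero entropy is $\nu$-null.

\smallskip
\emph{Step 2: the measure of a ball.}
Let $B$ be a closed ball of small radius $\rho$. It is covered by an $r$-cube $\sigma$ with $\|D\sigma\|\le C\rho$. Put $L=\max\{1,d/h\}$ and $n_0=\lceil L|\log\rho|\rceil$. For $n_0\le n\le2n_0$, let $\Gamma_n$ be the set of $x$ such that $f^nx\in\Gamma$ and $(x,x')\in\widehat\Gamma$ for some $x'\in B$. By (a),
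\begin{equation}\label{nuball}
\nu(B)\le C\rho^k\sum_{n=n_0}^{2n_0}\mu(\Gamma_n).
\end{equation}

Fix $n$ and an atom $\xi(x_0)$ with $x_0\in\Gamma$, and put $\tau=\tau_{x_0}$. Let $x\in\Gamma_n$ with $f^nx\in\xi(x_0)$. The corresponding point $x'$ gives a connection $c$ from $\sigma$ to $\tau$, and it follows the itinerary of $x$. The set $F_m(c)$ lies in the unit ball of a $k$-dimensional subspace, and $P_m(c)\subset\BB\cap C\rho\,D_{x'}f^m(\BB)$. Projecting along that subspace and using (b), we obtain
\begin{align*}
\vol(P_m(c)+F_m(c))&\le C\prod_{i>k}\min\{1,\rho e^{m\lambda_i+\eps n}\}
\le C\prod_{i>k}\big(\rho e^{m\lambda_i+\eps n}\big)^{e_i(s)}\\
&\le Ce^{d\eps n}\rho^{s-k}e^{m\chi^s(f,\mu)}\le Ce^{d\eps n}\rho^{s-k}e^{mh}.
\end{align*}
The same bound holds for $\omega_m(c)$, because $e^{-dRn}\le\rho^d$. Also $e^{-hn}\le\rho^d$. By (c) and Proposition \ref{key}, the point $x'$ follows a word $\yy'$ with
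\[
p_{\sigma,\tau}(\yy')\ge C^{-1}e^{-hn-(d+1)\eps n}\rho^{k-s}.
\]
There are at most $Ce^{hn+(d+10)\eps n}\rho^{s-k}$ such words. The orbit of $x$ stays within $2\eta$ of $\yy'$, so \eqref{cond} gives
\[
\mu_{x_0}^\xi(f^n\Gamma_n)\le Ce^{(d+12)\eps n}\rho^{s-k}.
\]
Integrating over the atoms gives the same bound for $\mu(\Gamma_n)$. By \eqref{nuball},
\[
\nu(B)\le C\rho^{\,s-2L(d+13)\eps}.
\]
By the mass distribution principle, $\dim_H(W\setminus Z)\ge s-2L(d+13)\eps$ whenever $h(f,Z)=0$. Since $L$ does not depend on $\eps$, the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{A}}\label{proofA}
Let $s=D(f,\EE)$. For $\mu\in\EE$, the stable manifolds of $\mu$-generic points lie in $G(\EE)$. So Proposition \ref{lower} gives $\dim_H^*G(\EE)\ge s$. It remains to show that $h(f,Z)=0$ and $\dim_P(G(\EE)\setminus Z)\le s$. Both are clear if $s=d$, so let $s<d$ and $k=\lfloor s\rfloor$.

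For $x\in G(\EE)$, the limit points of the empirical measures form a compact set of $s$-small measures. By Proposition \ref{pressure}, $x\in X_T$ for all large $T$.

If $x\in Z$, then $\kappa(x)\ge k+1$. Thus $\phi^s(E_T(x))\ge e^{-\eps T}$ for infinitely many $T$. For such large $T$, the point $x$ follows a word with $p_T(\yy)\ge e^{-\eps T}$, and there are at most $Te^{16\eps T}$ of these words. Hence $h(f,Z,2\eta)\le16\eps$. Since $\eta<\eps$ and $\eps$ is arbitrarily small, $h(f,Z)=0$.

For $b>0$, let $H_b$ be the set of $x\in G(\EE)$ with $a_{k+1}(E_T(x))\le e^{-bT}$ for all large $T$. It is covered by countably many sets as in Lemma \ref{cover}. So $\dim_PH_b\le s+\eps+17\eps/b$ for every $\eps$, that is, $\dim_PH_b\le s$. Finally, $G(\EE)\setminus Z=\bigcup_{j\ge1}H_{1/j}$. This proves Theorem \ref{A}.

\subsection{Proof of Theorem \ref{B}}
For almost every $f$, the map $g=f^{-1}$ is smoothly conjugate to a typical map. So we may apply the preceding sections to $g$, and the sets $E_T$, $X_T$ and $G(\cdot)$ now refer to $g$.

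Clearly $A\subset G(\EE(A))$. Conversely, the $g$-orbit of a point of $G(\EE(A))$ visits $U$ infinitely often, so the point lies in $A$. By Theorem \ref{A}, both essential dimensions of $A$ equal $D:=D(g,\EE(A))$.

Let $D\le s\le d$. The invariant measures on $A$ form a compact set of $s$-small measures. Empirical measures of long orbit segments in $\overline U$ are close to this set. By Proposition \ref{pressure},
\begin{equation}\label{inside}
f^T(U)\subset X_T\quad\text{for all large }T.
\end{equation}
Let $\sigma$ be one of the cubes in \eqref{cubes} for a word $\yy$. Put $\varsigma=g^T\sigma$, so that $\|D\varsigma\|\le1$. Where $D\varsigma$ is invertible, all singular values of its inverse are at least $1$, so $\phi^s((D\varsigma)^{-1})\le|\det D\varsigma|^{-1}$. By submultiplicativity,
\[
\phi^s(D_{\varsigma(z)}f^T)\,|\det D_z\varsigma|\le\phi^s(D_z\sigma)\le\phi^s(E_T(\sigma(z))).
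\]
By \eqref{inside}, $U$ is covered by the images under the maps $\varsigma$ of the sets where the right side is at most $p_T(\yy)$. The area formula gives
\[
\int_U\phi^s(D_xf^T)\,dx\le Ce^{\eps T}\sum_\yy p_T(\yy)\le CTe^{16\eps T}.
\]
Since $\eps$ is arbitrarily small, $\dim_{\mathrm{AL}}A\le D$.

For the converse, let $\mu\in\EE(A)$ have entropy $h>0$. Let it have $u$ positive exponents for $f$, with sum $\Lambda$. Then $u<D(g,\mu)$. Take $u\le s<D(g,\mu)$, so that $\chi^s(g,\mu)<h$. On the sets of Lemma \ref{volume},
\[
\phi^s(Df^n)\ge e^{n(\Lambda-\chi^s(g,\mu)-d\eps)}.
\]
For small $\eps$ these sets lie in $U$. By Katok's entropy formula \cite{Kat}, for large $n$ we can choose $e^{n(h-\eps'')}$ disjoint ones, where $\eps''\to0$ as $\eps\to0$. Therefore
\[
\liminf_{n\to\infty}\frac1n\log\int_U\phi^s(D_xf^n)\,dx\ge h-\chi^s(g,\mu)>0.
\]
Hence $\dim_{\mathrm{AL}}A\ge D$. This proves Theorem \ref{B}.

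\subsection{Proofs of Corollaries \ref{C} and \ref{D}}
The lower bound in Corollary \ref{C} follows from Theorem \ref{B}. Let $s=\max\{\dim_{\mathrm{AL}}A,\kappa(A)\}$, and assume $s<d$. By \eqref{inside} and the definition of $\kappa(A)$, the attractor lies in a single set $X$ of Lemma \ref{cover}, with $b$ independent of $\eps$. Hence $\overline{\dim}_BA\le s$.

For Corollary \ref{D}, let $\mu$ have $k$ negative exponents. There are horseshoes $\Lambda_j$ of stable dimension $k$ whose topological entropies tend to $h_\mu(f)$, and on which the exponents of all ergodic measures tend uniformly to those of $\mu$ (\cite{Kat,ACW}; see the statement in \cite[Section 3]{CWZ}). The Lyapunov dimension is increasing in the entropy and continuous at the data of $\mu$. Thus $D(f,\EE(\Lambda_j))\to D(f,\mu)=\dim_H^*G(\mu)$.

Every $x\in W^s(\Lambda_j)$ lies in $G(\EE(\Lambda_j))$, and $T_xM$ has an exponentially expanded subspace of dimension $d-k$. So $\kappa(x)\le k<D(f,\EE(\Lambda_j))$. Theorem \ref{A} and Proposition \ref{lower} now give
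\[
\dim_HW^s(\Lambda_j)=\dim_PW^s(\Lambda_j)=D(f,\EE(\Lambda_j)),
\]
and the corollary follows.

\end{document}
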